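\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newtheorem*{thmI}{Theorem I}
\newtheorem*{thmII}{Theorem II}
\newtheorem*{thmIII}{Theorem III}
\newtheorem*{key}{Key Lemma}
\newtheorem*{flem}{Fundamental Lemma}
\newtheorem*{add}{Addendum}
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem*{conv}{Attention/Convention}
\newtheorem{rem}[lem]{Remark}
\newtheorem{example}[lem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\df}[1]{\textit{\textbf{#1}}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Ch}{Ch}
\newcommand{\id}{\mathrm{id}}

\begin{document}
\title[Bi-Lipschitz arc-analytic equisingularity]{Equisingularity in $\R^n$ and $\C^n$ by\\ Bi-Lipschitz Arc-analytic Trivializations}
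\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Topological triviality has been strengthened in two different directions.

One is metric: Mostowski's stratifications are bi-Lipschitz trivial. The other is analytic and goes back to Kuo: Parusi\'nski and Paunescu proved Whitney's fibering conjecture with maps that send analytic arcs to analytic arcs. Koike's study of the Brian\c{c}on--Speder family shows that analytic control does not give metric control. This led Kuo and Paunescu (\cite{KP}), in their search for the strongest workable notion of triviality, to propose in $\R^2$ arc-analytic maps which also keep contact orders.

Can a single map be of both kinds, for arbitrary singularities and in any dimension?

It can. By Theorem I, every complex Lipschitz stratification has local trivializations which are at once bi-Lipschitz, subanalytic, blow-analytic, and holomorphic along the stratum. In the algebraic case they are semialgebraic. Theorem II is the resulting Lipschitz form of the fibering conjecture, over $\R$ and over $\C$. By Theorem III, semialgebraic subsets of $\R^n$ of bounded complexity have finitely many types under semialgebraic bi-Lipschitz arc-analytic homeomorphisms of $\R^n$.

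The trivialization is found by solving implicit equations built from the Chow forms of the skeleta.
\end{abstract}
\maketitle

\section{Results.}\label{Results}

Let $\K$ be $\R$ or $\C$. An \df{arc} is a real analytic germ $\gamma:(\R,0)\to\K^N$; the parameter takes both signs. A map is \df{arc-analytic} if its composite with every arc is an arc.

A map $\Psi(t,x)$, defined near $0\in\K^m\times\K^n$, is \df{arc-wise analytic} if $\Psi(t,\gamma(s))$ is real analytic in $(t,s)$ for every arc $\gamma$. It is \df{uniformly blow-analytic} if $\Psi(t,\sigma(z))$ is real analytic in $(t,z)$ for some finite composite $\sigma$ of real blowings-up, with smooth centres, of a neighbourhood of $0$ in the $x$-space. Arcs lift through $\sigma$, so the second property implies the first.

\smallskip
A \df{stratification} of an analytic subset $X$ of an open set $\Omega\subset\K^N$ is a filtration by closed analytic sets, the \df{skeleta},
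\[
X=X^d\supset X^{d-1}\supset\dots\supset X^0\supset X^{-1}=\emptyset ,
\]
in which $X^k\setminus X^{k-1}$ is empty or a manifold of pure dimension $k$. The components of these manifolds are the strata. A vector field is \df{stratified} if it is tangent to the strata. Write $\|v\|:=\sup|v|+\Lip v$.

For $\K=\C$, we call the stratification \df{Lipschitz} if it has the following extension property.
\begin{itemize}
\item[(E)] Given open sets $U'\Subset U\subset\Omega$, there is $C$ such that, whenever $X^{k-1}\subset W\subset X^k$ and $v$ is a stratified field on $W\cap U$, the restriction of $v$ to $W\cap U'$ extends to a stratified field on $X^k\cap U'$ of norm at most $C\|v\|$.
\end{itemize}
Every Lipschitz stratification in the sense of Mostowski \cite{Mo} satisfies (E): multiply $v$ by a cut-off function and apply \cite[Proposition 1.5]{Pa}, where the extension property is shown to characterize Mostowski's conditions. Property (E) survives local holomorphic changes of coordinates. It also survives the addition of $\Omega\setminus X$ as a stratum, so we may always stratify the ambient space.

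\begin{thmI}
Take a Lipschitz stratification of a neighbourhood of $0$ in $\C^m\times\C^n$ in which the stratum through $0$ is $\C^m\times 0$. There is a germ of homeomorphism
\[
\Phi(t,x)=(t,\Psi(t,x))=(t,\Psi_t(x)),\qquad \Psi(0,x)=x,\quad\Psi(t,0)=0,
\]
with the following six properties.
\begin{itemize}
\item[(I.1)] $\Psi$ is holomorphic in $t$, and each leaf $t\mapsto\Phi(t,x)$ lies in one stratum.
\item[(I.2)] $\Phi$ is bi-Lipschitz, and $\Lip(\Psi_t-\id)\le C|t|$. The tangent spaces of the leaves form a Lipschitz distribution.
\item[(I.3)] $\Phi$ is subanalytic, and it is semialgebraic if the skeleta are. For each stratum $S$, $\Phi:\Phi^{-1}(S)\to S$ is a real analytic diffeomorphism.
\item[(I.4)] $\Psi$ is uniformly blow-analytic, hence arc-wise analytic, and $\Phi^{-1}$ is arc-analytic.
\item[(I.5)] If the zero set of a holomorphic germ $f$ is a union of strata, then
\[
|f(\Phi(t,x))-f(0,x)|\le C_f\,|t|\,|f(0,x)| .
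\]
\item[(I.6)] If the skeleta are invariant under complex conjugation, then $\Phi$ commutes with it, and the restriction of $\Phi$ to $\R^m\times\R^n$ also satisfies {\rm(I.4)}.
\end{itemize}
\end{thmI}

In particular, \emph{every complex Lipschitz stratification is arc-wise analytic} in the sense of \cite{PP}, with no refinement needed.

\begin{thmII}
Let $f_1,\dots,f_p$ be $\K$-analytic germs at $0\in\K^N$. A neighbourhood of $0$ has a $\K$-analytic stratification such that each $f_i^{-1}(0)$ is a union of strata and the following holds. At every point, in suitable $\K$-analytic coordinates, there is a trivialization $\Phi$ along the stratum which satisfies {\rm(I.1)--(I.4)}, and {\rm(I.5)} for each $f_i$. (For $\K=\R$, read ``analytic'' for ``holomorphic''.) If the $f_i$ are polynomials, then the strata, the coordinates and $\Phi$ are semialgebraic.
\end{thmII}

The maps $\Psi_t^{\pm1}$ send arcs to arcs and, being bi-Lipschitz, keep all contact orders. These are the two requirements on arcs which \cite{KP} imposed in the plane. For deformations we obtain the following.

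\begin{add}
Let $f(t,x)=f_t(x)$ be a $\K$-analytic germ at $0\in\K^m\times\K^n$, with components $f^1,\dots,f^p$. Some neighbourhood of $0\in\K^m$ is covered by finitely many connected $\K$-analytic submanifolds $T$ with this property. For $t_0\in T$, and $t\in T$ near $t_0$, there are homeomorphisms $\Psi_t$ of $(\K^n,0)$ such that
\[
\Lip(\Psi_t-\id)\le C|t-t_0|,\qquad |f^i_t\circ\Psi_t-f^i_{t_0}|\le C|t-t_0|\,|f^i_{t_0}| .
\]
The map $\Psi$ is subanalytic, $\K$-analytic in $t$ and arc-wise analytic, and the $\Psi_t^{-1}$ are arc-analytic. If $f_t(0)\equiv0$, the germs $f_t$, $t\in T$, are contact equivalent by bi-Lipschitz maps which are arc-analytic together with their inverses. If $f$ is polynomial, all these maps are semialgebraic.
\end{add}

Write $(f_1,\dots,f_p)\sim(g_1,\dots,g_p)$, for real polynomials on $\R^n$, if there is a semialgebraic bi-Lipschitz homeomorphism $h$ of $\R^n$, with $h$ and $h^{-1}$ arc-analytic, such that
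\[
g_i\circ h=u_if_i,\qquad C^{-1}\le u_i\le C,\qquad 1\le i\le p .
\]

\begin{thmIII}
For given $n,p,d$, the $p$-tuples of real polynomials of degree at most $d$ on $\R^n$ fall into finitely many $\sim$-classes. Hence the subsets of $\R^n$ defined by sign conditions on such tuples have finitely many types under semialgebraic bi-Lipschitz homeomorphisms of $\R^n$ which are arc-analytic in both directions.
\end{thmIII}

\begin{rem}
The closest earlier results are these.

Bi-Lipschitz triviality along strata is due to Mostowski \cite{Mo} and, over $\R$, to Parusi\'nski \cite{Pa}. Their maps are flows of Lipschitz vector fields, and such flows need not be subanalytic. Valette \cite{V1,V2} obtained semialgebraic and subanalytic bi-Lipschitz trivializations. His construction uses real stratifications of its own and is piecewise, so it gives no analyticity on arcs.

Kuo \cite{Kuo} proved blow-analytic finiteness for isolated singularities. Whitney's fibering conjecture \cite{Wh} was proved by Hardt and Sullivan \cite{HS}, and in arc-wise analytic form by Parusi\'nski and Paunescu \cite{PP}. The maps of \cite{PP} keep the size of the distance to the stratum, but no bound is given there for the distance between two arbitrary points. Koike's example is in \cite{Ko}.

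Cubides Kovacsics and Halupczok \cite{CH} report Parusi\'nski's call for a notion of stratification which is both Lipschitz and arc-wise analytic. They construct an analogue over valued fields, which induces Lipschitz stratifications over $\C$, and leave open whether it gives any arc-wise analyticity over $\C$. By Theorem I it does.

Finiteness for bi-Lipschitz contact equivalence, without arc-analyticity, is due to Ruas and Valette \cite{RV}.
\end{rem}

\begin{example}
In (I.2), ``bi-Lipschitz'' cannot be replaced by ``$C^1$'', because of Whitney's four lines $xy(x-y)(x-ty)=0$. In (I.5), the right side cannot be replaced by $0$: the family $x^3-3txy^4+2y^6$ has continuous moduli for bi-Lipschitz right equivalence \cite{HP}.
\end{example}

\begin{example}\label{cusps}
Lipschitz and arc-analytic data cannot always be extended together. On $\{y^2=x^3\}\cup\{y^2=-x^3\}\subset\R^2$, the function $|x|$ is Lipschitz and arc-analytic. Every Lipschitz extension equals $|x|+O(|x|^{3/2})$ on the $x$-axis, so none is arc-analytic. This is why our real results are deduced from the complexification.
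\end{example}

We do not claim that $\Psi_t$ lifts to an analytic isomorphism between two modifications, as in Kuo's original definition of a blow-analytic homeomorphism.

\section{Chow Forms.}\label{Chow}

\begin{conv}
``Definable'' means globally subanalytic or, if the given skeleta are semialgebraic, semialgebraic. We work with germs at $0$ and shrink their representatives finitely many times without comment. The letters $C,c$ denote positive constants, independent of the points considered, and $a\asymp b$ means $ca\le b\le Ca$. For $Z\subset\C^m\times\C^n$, put $Z(t):=\{y\mid(t,y)\in Z\}$.
\end{conv}

We use two consequences of tameness. The first is the entropy bound of \cite[Chapter 5]{YC}: in a definable family of subsets of a fixed ball, each member of real dimension at most $q$ is covered by $C\eps^{-q}$ balls of radius $\eps<1$. Comparing volumes gives:
\begin{itemize}
\item[(T)] In every affine disc of given radius and of real dimension greater than $q$, some point is at distance at least $c$ from such a member. The constant $c$ is uniform over the family.
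\end{itemize}

The second is a form of the classical link between valency and doubling inequalities; compare \cite{RY}.

\begin{lem}\label{Harnack}
Let $D\subset\C^k$ be open and convex, $K\subset D$ compact, and $r>0$. Consider holomorphic functions $h$ on $D$ which belong to one definable family. There is $C$ such that:
\begin{itemize}
\item[(i)] if $h$ has no zero, then $\max_K|h|\le C\min_K|h|$;
\item[(ii)] $\max_K|h|\le C\max_B|h|$ for every closed ball $B\subset K$ of radius $r$.
\end{itemize}
\end{lem}

\begin{proof}
The set $\{\operatorname{Re}h=0\}$ meets a segment in a uniformly bounded number of points and intervals. So $\arg h$ changes by a bounded amount along any segment free of zeros. In (i), the pluriharmonic function $\arg h$ therefore has bounded oscillation on $D$. Its gradient is bounded on the convex hull of $K$, and by the Cauchy--Riemann equations so is the gradient of $\log|h|$.

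For (ii), assume $h\not\equiv 0$. Join the centre of $B$ by a segment to a point where $\max_K|h|$ is attained, and restrict $h$ to a complex line containing the segment. In this line take a rectangle inside $D$ which contains the $c$-neighbourhood of the segment and has no zero on its boundary. By the argument principle it contains a bounded number of zeros. Write $h=ph_1$, where $p$ is the monic polynomial with these zeros. Along a segment avoiding them, $\arg p$ changes by at most $\pi\deg p$. So $\arg h_1$ has bounded oscillation on the rectangle. As in (i), $|h_1|$ is constant up to a bounded factor on the $c/2$-neighbourhood of the segment. For $p$, the required inequality is the equivalence of norms on polynomials of bounded degree.
\end{proof}

The next lemma provides equations for $Z$ whose size is controlled by the secants to $Z$ alone.

\begin{flem}
Let $Z\subset\C^m\times\C^n$ be an analytic germ of pure dimension $m+j$, with $j<n$ and $\dim Z(0)\le j$. There are $\kappa>0$ and a definable holomorphic germ $F(t,y)$, with values in some $\C^r$, such that $F(0,\cdot)$ has zero set $Z(0)$ and the following holds.

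Let $V$ be a neighbourhood of $0\in\C^n$, and let $U$ be a sufficiently small neighbourhood of $0\in\C^{m+n}$. Take a definable family of holomorphic maps $\zeta\mapsto(t(\zeta),y(\zeta))$ from the unit ball of $\C^k$ to $U$, with $t(0)=0$ and $x:=y(0)\notin Z(0)$. Suppose that for each $\zeta$ and each $a'\in Z(t(\zeta))\cap V$ there is $a\in Z(0)$ with
\begin{equation}\label{secant}
|(y(\zeta)-a')-(x-a)|\le\kappa|x-a| .
\end{equation}
Then $|F(t(\zeta),y(\zeta))|\le C|F(0,x)|$ for $|\zeta|\le1/2$, uniformly over the family.

If $Z$ is invariant under conjugation, then conjugating the coefficients permutes the components of $F$.
\end{flem}

\begin{proof}
Choose a linear map $\pi_0:\C^n\to\C^j$, with real coefficients, whose kernel meets the tangent cone of $Z(0)$ only at $0$. Let $\Lambda$ be a small closed ball about $(\pi_0,0)$ in the space of linear maps $L=(\pi,\ell):\C^n\to\C^j\times\C$. There is a ball $V_0$ about $0$ such that $\ker\pi\cap Z(0)\cap\overline{V_0}=\{0\}$ for all $L$ near $\Lambda$. Replace $Z$ by its part over $V_0$.

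The map $(L,t,a)\mapsto(L,t,\pi a)$, $a\in Z(t)$, is then a finite branched covering over a neighbourhood of $\Lambda\times0\times0$. Its fibres tend to $a=0$, uniformly in $L$, as $(t,\pi a)\to0$. Counting multiplicities, define the \df{local Chow form}
\[
\Ch(L,t,y):=\prod_{a\in Z(t),\ \pi a=\pi y}\ell(y-a).
\]
It is holomorphic and definable. It vanishes exactly when $L(y-a)=0$ for some $a\in Z(t)$. For $(t,y)\in U$, all such $a$ lie in $V$.

Take $x\notin Z(0)$. For fixed $a\in Z(0)$, the equation $L(x-a)=0$ imposes $j+1$ independent conditions on $L$. Since $\dim Z(0)\le j$, the set
\[
\Sigma_x:=\{L\in\Lambda\mid L(x-a)=0\text{ for some }a\in Z(0)\}
\]
has positive codimension. By (T), $\Lambda\setminus\Sigma_x$ contains a ball of radius $4c_0$, with $c_0$ independent of $x$. Fix a finite $c_0$-net $L_1,\dots,L_r$ of $\Lambda$, invariant under conjugation, and put
\[
F(t,y):=\bigl(\Ch(L_1,t,y),\dots,\Ch(L_r,t,y)\bigr).
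\]
For each $x\notin Z(0)$, some ball $B(L_i,3c_0)$ lies in $\Lambda\setminus\Sigma_x$. In particular $F(0,x)\ne0$. Moreover,
\[
|L(x-a)|\ge c_0|x-a|\qquad\text{for } L\in B(L_i,2c_0),\ a\in Z(0).
\]
Otherwise, adding to $L$ a rank one map of norm less than $c_0$ would give a point of $\Sigma_x$.

Take $\kappa\le1/2$ with $\kappa\max_\Lambda\|L\|<c_0$. By \eqref{secant}, $\Ch(L,t(\zeta),y(\zeta))$ has no zero for $L\in B(L_i,2c_0)$, $|\zeta|<1$. By Lemma \ref{Harnack}(i), it is bounded by $C|\Ch(L_i,0,x)|\le C|F(0,x)|$ for $L\in B(L_i,c_0)$, $|\zeta|\le1/2$. Lemma \ref{Harnack}(ii), in the variable $L$, extends this bound to all of $\Lambda$, and so to $L_1,\dots,L_r$.
\end{proof}

\section{Vector fields.}\label{vf}

Take the stratification of Theorem I. Write $Y_j:=X^{m+j}$ and $S_j:=Y_j\setminus Y_{j-1}$, so that $Y_0=\C^m\times0$ near $0$.

A \df{motion} is a Lipschitz germ $\Psi:\C^m\times\C^n\to\C^n$, holomorphic in $t$, with $\Psi(0,x)=x$ and $\Psi(t,0)=0$. Apply Cauchy's inequalities to $(\Psi(t,x)-\Psi(t,x'))/|x-x'|$. They show that $\partial_t\Psi$ is Lipschitz and that $\Lip(\Psi_t-\id)\le C|t|$. So $\Phi=(t,\Psi)$ is a germ of bi-Lipschitz homeomorphism, and every motion satisfies (I.2).

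We prove by induction on $j$, $0\le j\le n-1$, that there is a definable motion $\Psi$ for which the following hold.
\begin{itemize}
\item[(H1)] $\Phi(\C^m\times Y_i(0))=Y_i$, and $S_i(0)$ is empty or an $i$-dimensional manifold, for $i\le j$.
\item[(H2)] $\Psi$ is real analytic on $\C^m\times S_i(0)$ for $i\le j$, and on $\C^m\times(\C^n\setminus Y_j(0))$.
\item[(H3)] There is a real analytic germ $Q(x)$, positive off $Y_j(0)$, such that $\Psi(Q(x)\tau,x)$ is real analytic at $(\tau,x)=0$.
\item[(H4)] There are an integer $M\ge1$ and a quotient $R(x)$ of two real analytic germs, both positive off $Y_j(0)$, such that $R\asymp\dist(x,Y_j(0))^{2M}$ and $|\nabla R|\le CR/\dist(x,Y_j(0))$.
\end{itemize}
For $j=0$, take $\Psi=x$, $Q=1$, $R=|x|^2$.

Now fix $1\le j\le n-1$, and let $\Psi$ be the motion given for $j-1$. We may assume that the germ of $S_j$ is not empty. Put
\[
\delta(x):=\dist(x,Y_{j-1}(0)),\qquad\rho(x):=\dist(x,Y_j(0))\le\delta(x).
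\]
In this section we correct $\Psi$ on $Y_j(0)$. The correction is extended to $\C^n$ in \S\ref{proof}.

\smallskip
The fields $\Phi_*(\partial/\partial t_i)$ are Lipschitz, and they are stratified on $Y_{j-1}$. Extend them from $Y_{j-1}$ to $Y_j$ by (E). The matrix of their $t$-components is the identity on $Y_{j-1}$, hence invertible near $0$. Multiplying by its inverse, we get a Lipschitz map $v:Y_j\to\operatorname{Hom}(\C^m,\C^n)$ such that each field $(\tau,v\tau)$, $\tau\in\C^m$, is stratified, and $v\circ\Phi=\partial_t\Psi$ on $\C^m\times Y_{j-1}(0)$.

In particular, $S_j\to\C^m$ is a submersion. For $p=(t,y)\in S_j$, let $T_p\subset\C^n$ be the tangent space of $S_j(t)$ at $y$, and let $P_p$ be the orthogonal projection onto it. If $p=(0,a)$, we write $T_a$, $P_a$.

Comparing $a$ with a nearest point of $Y_{j-1}(0)$ gives
\begin{equation}\label{error}
|\partial_t\Psi(t,a)-v(t,y)|\le C\bigl(\delta(a)+|y-\Psi(t,a)|\bigr),\qquad(t,y)\in Y_j .
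\end{equation}
We also have Mostowski's inequality
\begin{equation}\label{P1}
\|P_p-P_q\|\le C|p-q|/\dist(p,Y_{j-1}),\qquad p,q\in S_j .
\end{equation}
Indeed, let $e\in T_p$ be a unit vector. Apply (E) to the field which is $0$ on $Y_{j-1}$ and $(0,\dist(p,Y_{j-1})e)$ at $p$. If $(\xi',\xi'')$ is the extension, then $(\xi''-v\xi')(q)$ lies in $T_q$, within $C|p-q|$ of $\dist(p,Y_{j-1})e$.

Next we show that, for $a\in S_j(0)$ and $(t,y)\in S_j$,
\begin{equation}\label{P2}
\|P_{(t,y)}-P_a\|\le C\bigl(|t|+|y-\Psi(t,a)|/\delta(a)\bigr).
\end{equation}
Solve $\dot z=v(st,z)t$, $z(0)=a$, with $z(s)\in S_j(st)$. By \eqref{error} and Gronwall's inequality, $|z(s)-\Psi(st,a)|\le C|t|\delta(a)$. Since $\Phi$ is bi-Lipschitz, $(st,z(s))$ stays at distance at least $c\delta(a)$ from $Y_{j-1}$. So the solution exists for $0\le s\le1$. The map $a\mapsto z(1)$ sends $S_j(0)$ into $S_j(t)$, and differs from the identity by a map with Lipschitz constant $C|t|$. Taking limits of secants, we get $\|P_{(t,z(1))}-P_a\|\le C|t|$. Now \eqref{P2} follows from \eqref{P1} with $p=(t,z(1))$.

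\begin{lem}\label{psi}
There is a continuous definable germ $\psi:\C^m\times Y_j(0)\to\C^n$, holomorphic in $t$, equal to $\Psi$ over $Y_{j-1}(0)$, with $\psi_0=\id$ and $\Lip(\psi_t-\id)\le C|t|$. On $\C^m\times S_j(0)$ it is real analytic, $(t,\psi)$ maps this set onto $S_j$, and
\begin{equation}\label{normal}
P_a\bigl(\psi(t,a)-\Psi(t,a)\bigr)=0,\qquad|\psi(t,a)-\Psi(t,a)|\le C|t|\delta(a).
\end{equation}
\end{lem}

\begin{proof}
When $\|P_p-P_a\|<1/2$, let $\Gamma(a,p)$ be the projection onto $T_p$ along $T_a^\perp$. It is a bounded Lipschitz function of $(P_a,P_p)$, and $P_a\Gamma=P_a$. For $a\in S_j(0)$, solve
\begin{equation}\label{ode}
\dot y=v(p)t+\Gamma(a,p)\bigl(\partial_t\Psi(st,a)-v(p)\bigr)t,\qquad p=(st,y)\in S_j,\quad y(0)=a .
\end{equation}
As long as the solution exists, $P_a(y-\Psi(st,a))$ has zero derivative, and \eqref{error} gives $|y-\Psi(st,a)|\le C|t|\delta(a)$. So $\dist(p,Y_{j-1})\ge c\delta(a)$, and $\|P_p-P_a\|\le C|t|$ by \eqref{P2}. For small $t$, uniformly in $a$, the solution therefore exists on $[0,1]$. Put $\psi(t,a):=y(1)$. This is continuous and satisfies \eqref{normal}, so it extends continuously by $\Psi$ over $Y_{j-1}(0)$.

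Take two solutions $y_1,y_2$, starting at $a_1,a_2$. By \eqref{P1}, their operators $\Gamma$ differ by at most $C(|a_1-a_2|+|y_1-y_2|)/\delta(a_1)$. For $y_1$, the bracket in \eqref{ode} has norm at most $C\delta(a_1)$. Hence
\[
|\dot y_1-\dot y_2|\le C|t|\bigl(|a_1-a_2|+|y_1-y_2|\bigr).
\]
Gronwall's inequality gives the Lipschitz bound on $S_j(0)$. For a pair with one point in $Y_{j-1}(0)$, the bound follows from \eqref{normal}.

Let $G$ be the set of $(t,a,y)$ such that $a\in S_j(0)$, $(t,y)\in S_j$, $P_a(y-\Psi(t,a))=0$, and $P_a$ is injective on $T_{(t,y)}$. It is definable. By the Implicit Function Theorem, it is locally the graph of a real analytic function of $(t,a)$, holomorphic in $t$. The graph of $\psi$ over $S_j(0)$ is a continuous section of $G$, hence a union of components of $G$. This gives the definability and the analyticity.

Finally, take $(t,y)\in S_j$ near $0$. The backward flow of the stratified Lipschitz field $(t,vt)$ gives a path $z(s)\in S_j(st)$, $0\le s\le 1$, near $0$, with $z(1)=y$. Consider the set of $s$ for which $z(s)\in\psi_{st}(S_j(0))$. It contains $0$. It is open, by invariance of domain for the injective map $(t,\psi)$. It is closed, because the preimages have norm at most $2|z(s)|$ and $Y_{j-1}(0)$ is sent into $Y_{j-1}$. So it contains $1$.
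\end{proof}

Let $Z$ be the closure of $S_j$. It is analytic of pure dimension $m+j$, and $Z(0)\subset Y_j(0)$. Let $F$ be given by the Fundamental Lemma. By continuity, every $a'\in Z(t)$ near $0$ is $\psi_t(a)$ for some $a\in Z(0)$.

For $x\notin Y_j(0)$, choose a nearest point $b\in Y_j(0)$, and write
\[
\rho=\rho(x),\quad\delta=\delta(x),\quad\mu:=|F(0,x)|,\quad y_0(t):=x+\psi(t,b)-b .
\]
If $\rho\le\delta/2$, then $b\in S_j(0)$ and $\delta(b)\asymp\delta$. Below, $\partial^\alpha$ and $\partial_e$ are holomorphic derivatives in $y$.

\begin{lem}\label{est}
There are $c_1>0$, $0<\eps\le1/2$ and an integer $k_0$ with the following properties.
\begin{itemize}
\item[(a)] For all $\alpha$ and $|t|,|u|\le c_1$: $\ |\partial^\alpha F(t,y_0(t)+\rho u)|\le C_\alpha\,\mu\rho^{-|\alpha|}$.
\item[(b)] If $\rho\le\eps\delta$ and $e\in T_b$, $|e|=1$, then $|\partial_e\partial^\alpha F(0,x)|\le C_\alpha\,\mu\rho^{-|\alpha|}/\delta$ for all $\alpha$.
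\item[(c)] If $\rho\le\eps\delta$ and $e\perp T_b$, $|e|=1$, then $|\partial_e\partial^\alpha F(0,x)|\ge c\,\mu\rho^{-|\alpha|-1}$ for some $|\alpha|\le k_0$.
\end{itemize}
\end{lem}

\begin{proof}
For $a\in Z(0)$ we have $\rho\le|x-a|$ and $|a-b|\le2|x-a|$.

(a) If $a'=\psi_t(a)$, then
\[
|(y_0(t)+\rho u-a')-(x-a)|\le C|t||a-b|+\rho|u|\le C(|t|+|u|)|x-a| .
\]
So the Fundamental Lemma applies, on a ball of fixed radius, to the maps $(t,u)\mapsto(t,y_0(t)+\rho u)$. These form a definable family with parameters $(x,b)$. This proves the case $\alpha=0$, and Cauchy's inequalities give the rest.

(b) By \eqref{P1}, $q\mapsto\Gamma(b,(0,q))e$ is a holomorphic tangent field on $S_j(0)\cap B(b,c_2\delta)$, for some small $c_2>0$. It is bounded by $2$ and has Lipschitz constant $C/\delta$. Let $\varphi_\zeta$ be its flow for the complex time $\delta\zeta$. For $|\zeta|\le c$, this is defined on $S_j(0)\cap B(b,c_2\delta/2)$, and $\Lip(\varphi_\zeta-\id)\le C|\zeta|$. The curve $\varphi_\zeta(b)$ is the continuous solution $q\in S_j(0)$ of $P_b(q-b)=\delta\zeta e$ which starts at $b$. As in Lemma \ref{psi}, its graph is a component of a definable set; so these curves belong to one definable family.

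Put $y(\zeta,u):=x+\varphi_\zeta(b)-b+\rho u$, and assume $\eps\le c_2/8$. Given $a'\in Z(0)$, take $a:=\varphi_{-\zeta}(a')$ if $|a'-b|<c_2\delta/4$. Otherwise take $a:=a'$, and note that then $|x-a|\ge c_2\delta/8$. In both cases the left side of \eqref{secant} is at most $C(|\zeta|+|u|)|x-a|$. Thus $|F(0,y(\zeta,u))|\le C\mu$ on a ball of fixed radius. The derivative $\partial_\zeta\partial_u^\alpha$ of this function at $0$ is $\delta\rho^{|\alpha|}\partial_e\partial^\alpha F(0,x)$, and (b) follows.

(c) Suppose that no choice of $\eps$, $k_0$, $c$ works near $0$. Then there are $x_i\to0$, with $\rho_i/\delta_i\to0$, and unit vectors $e_i\perp T_{b_i}$, such that the maps
\[
G_i(u):=F(0,x_i+\rho_iu)/\mu_i
\]
satisfy $\partial_{e_i}\partial^\alpha G_i(0)\to0$ for every $\alpha$. By (a) and Lemma \ref{Harnack}(ii), they are uniformly bounded on any given ball, for large $i$. Pass to a subsequence along which
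\[
G_i\to G,\qquad e_i\to e,\qquad T_{b_i}\to T,\qquad(b_i-x_i)/\rho_i\to u_0 .
\]
Then $G$ is entire, $|G(0)|=1$, $G(u_0)=0$, and $\partial_eG=0$. By (b), $G$ is also constant along $T$. So $G$ vanishes on $u_0+T+\C e$, an affine space of complex dimension $j+1$.

The sets $(Z(0)-x_i)/\rho_i$ have complex dimension at most $j$. By (T), the unit disc about $u_0$ in our affine space contains points $u_i$ at distance at least $c$ from them. Since $\delta_i/\rho_i\to\infty$, we get $\rho(x_i+\rho_iu_i)\ge c\rho_i$. Apply (a) at the point $x_i+\rho_iu_i$, with $t=0$. It gives $|G_i|\le C|G_i(u_i)|$ on a ball of fixed radius about $u_i$. But $G_i(u_i)\to0$. So $G$ vanishes on an open set, a contradiction.
\end{proof}

We can now prove (H4) for $j$. Replace the function given for $j-1$ by a power $R_-\asymp\delta^{2M}$, with $M$ divisible by $(k_0+1)!$. Define $R$ by
\[
\frac1R:=\frac1{R_-}+\sum_{1\le|\alpha|\le k_0+1}\left(\frac{|\partial^\alpha F(0,x)|^2}{|F(0,x)|^2}\right)^{M/|\alpha|}.
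\]
By (a), the right side is at most $C\rho^{-2M}$, and its gradient is at most $C\rho^{-2M-1}$. It is at least $c\rho^{-2M}$: use (c) if $\rho\le\eps\delta$, recalling that $j<n$, and use the first term otherwise. This is (H4).

\section{Proof of Theorem I.}\label{proof}

We must extend $\psi$ to $\C^n$, and Example \ref{cusps} warns against relying on a general extension theorem. Instead, we send $x$ to the point $y$ where the jet of $F(t,\cdot)$ best matches the jet of $F(0,\cdot)$ at $x$. By Lemma \ref{est}, this locates $y$ in the directions normal to $Z$. The old motion locates it in the tangent directions. All weights will be quotients of real analytic functions, like the partitions of unity in \cite{KP} and the interpolation weights in \cite{PP}.

Let $h$ run over the components of $\partial^\alpha F$, $|\alpha|\le k_0$. Write $dh$ for the row vector $\partial_yh(0,x)$, and $dh^*$ for its conjugate transpose. For $x\notin Y_j(0)$, put
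\[
w_h(x):=\frac{|dh|^{2M-2}R^{|\alpha|+1}}{|F(0,x)|^{2M}},\qquad A(x):=\sum_hw_h\,dh^*dh .
\]
For an $n\times n$ matrix $X$, let $\Pi(X)$ be the coefficient of $z^{j-1}$ in the adjugate matrix $\adj(X+zI)$. Put
\[
B(x):=\Pi(A(x))+\frac{R(x)}{R_-(x)}\,I .
\]
Our equation is $E=0$, where
\begin{equation}\label{E}
E(t,x,y):=\sum_hw_h\,dh^*\,\bigl(h(t,y)-h(0,x)\bigr)+B(x)\bigl(y-\Psi(t,x)\bigr).
\end{equation}
It is holomorphic in $(t,y)$, and $E(0,x,x)=0$.

\begin{key}
For $x\notin Y_j(0)$, the equation $E=0$ has a unique holomorphic solution $y=\widetilde\Psi(t,x)$ with $\widetilde\Psi(0,x)=x$, on a ball of $t$ independent of $x$. Put $\widetilde\Psi:=\psi$ over $Y_j(0)$. Then $\widetilde\Psi$ is a definable motion which satisfies {\rm(H1)--(H3)} for $j$.
\end{key}

\begin{proof}
A prime denotes the derivative in $x$ along a real unit vector. The point $b$, and $P:=P_b$, $P^\perp:=I-P$, are chosen after differentiating.

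\smallskip
\emph{The matrices.} Put $\lambda_h:=\mu\rho^{-|\alpha|-1}$. By Lemma \ref{est}(a) and (H4),
\begin{equation}\label{weights}
|dh|+\rho|dh'|\le C\lambda_h,\qquad w_h+\rho|w_h'|\le C\lambda_h^{-2}.
\end{equation}
So $A$, $\rho A'$, $B$ and $\rho B'$ are bounded. The matrix $A$ is Hermitian and positive semidefinite. Diagonalizing it shows that $\Pi(A)$ is so too.

Suppose $\rho\le\eps\delta$. Lemma \ref{est}(b) gives $|dh\,P|+\rho|dh'P|\le C\lambda_h\rho/\delta$, whence
\[
\|AP\|+\rho\|A'P\|\le C\rho/\delta .
\]
For a unit vector $e\perp T_b$, Lemma \ref{est}(c) gives
\[
\langle Ae,e\rangle=\sum_h w_h|dh\,e|^2\ge c\sum_h\bigl(|dh\,e|/\lambda_h\bigr)^{2M}\ge c .
\]
Let $\mathcal L$ be the linear space of matrices $X$ with $XP=PX=0$. Since $\dim T_b=j$, a computation in block form gives
\[
\Pi(X)=\det(X|_{T_b^\perp})\,P,\qquad X\in\mathcal L .
\]
The Hermitian matrices $A$ and $\rho A'$ are within $C\rho/\delta$ of $P^\perp AP^\perp$ and $\rho P^\perp A'P^\perp$, which lie in $\mathcal L$. Now $\Pi$ is a fixed polynomial map. So $\Pi(A)$ and $\rho\,\Pi(A)'=d\Pi_A(\rho A')$ are within $C\rho/\delta$ of multiples of $P$, and for $\Pi(A)$ the coefficient is at least $c$. Also $R/R_-\asymp(\rho/\delta)^{2M}$, and $\rho|(R/R_-)'|\le CR/R_-$. Therefore
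\begin{equation}\label{Bnormal}
\|BP^\perp\|+\rho\|B'P^\perp\|\le C\rho/\delta\qquad(\rho\le\eps\delta).
\end{equation}

We also see that $A+\Pi(A)\ge cI$ when $\rho/\delta$ is below a small constant. Above this constant, $R/R_-\ge c$. Thus, for all $x\notin Y_j(0)$,
\begin{equation}\label{positive}
A+B\ge cI .
\end{equation}

Put $\nu:=y_0(t)-\Psi(t,x)$. Since $\Lip(\Psi_t-\id)\le C|t|$, we have
\[
\nu=\psi(t,b)-\Psi(t,b)+O(|t|\rho).
\]
If $\rho\le\eps\delta$, the difference on the right is normal to $T_b$ and of size at most $C|t|\delta$, by \eqref{normal}; so \eqref{Bnormal} applies to it. If $\rho>\eps\delta$, it is itself $O(|t|\rho)$. In both cases,
\begin{equation}\label{residual}
|B\nu|+\rho|B'\nu|\le C|t|\rho .
\end{equation}

\emph{Existence.} Fix $x$, and put $\mathcal E(t,u):=\rho^{-1}E(t,x,y_0(t)+\rho u)$. By Lemma \ref{est}(a), $|h|\le C\lambda_h\rho$ at all the points involved. With \eqref{weights} and \eqref{residual}, this shows that the holomorphic map $\mathcal E$ is bounded on $|t|,|u|\le c_1$, uniformly in $x$. Moreover $\mathcal E(0,0)=0$ and $\partial_u\mathcal E(0,0)=A+B$.

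By \eqref{positive}, Cauchy's inequalities and the contraction principle, there are $c_3,c_4>0$, independent of $x$, with the following property. For $|t|\le c_4$, $\mathcal E(t,\cdot)$ has exactly one zero $u(t)$ in $|u|\le c_3$. This zero is holomorphic in $t$, $|u(t)|\le C|t|$, and $\|(\partial_u\mathcal E)^{-1}\|\le C$ there. Put
\[
\widetilde\Psi(t,x):=y_0(t)+\rho u(t).
\]
This continues the unique local solution at $t=0$, so it does not depend on $b$. The description just given shows that it is definable.

Near any $(t,x)$ with $x\notin Y_j(0)$, the Implicit Function Theorem gives a real analytic solution of $E=0$ through $\widetilde\Psi(t,x)$. At nearby points the nearest point $b$ moves by at most $3\rho$, so $y_0$ moves by at most $C|t|\rho+o(1)$. If $c_4$ is small, this solution stays in the ball of uniqueness, and so equals $\widetilde\Psi$. Thus $\widetilde\Psi$ is real analytic off $Y_j(0)$.

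\smallskip
\emph{The Lipschitz bound.} Differentiate \eqref{E} in $x$, with $t,y$ fixed:
\[
E'=\sum_h(w_hdh^*)'\bigl(h(t,y)-h(0,x)\bigr)-\sum_hw_hdh^*\,h(0,x)'+B'(y-\Psi)-B\Psi' .
\]
At $y=\widetilde\Psi(t,x)$, the two sums are bounded, by \eqref{weights}. The third term is bounded by \eqref{residual}, since $y-\Psi=\nu+\rho u$. The last is bounded because $\Psi$ is Lipschitz. Hence $\widetilde\Psi'=-(\partial_yE)^{-1}E'$ is uniformly bounded off $Y_j(0)$.

Since $|\widetilde\Psi(t,x)-\psi(t,b)|\le C\rho$, the map $\widetilde\Psi_t$ is continuous across $Y_j(0)$. This set has real codimension at least $2$, so generic segments miss it. Therefore $\widetilde\Psi_t$ is Lipschitz, uniformly in $t$. Being bounded and holomorphic in $t$, $\widetilde\Psi$ is a motion. Properties (H1) and (H2) now follow from Lemma \ref{psi} and the induction hypothesis.

\smallskip
\emph{Property} (H3). We use the substitution familiar from Eisenstein's theorem and from Tougeron's implicit function theorem. The $w_h$ and the entries of $B$ have a common real analytic denominator $q(x)$, positive off $Y_j(0)$. Let $Q$ be the germ given for $j-1$. Then $q(x)E(Q(x)\tau,x,x+z)$ is real analytic at $0$ and holomorphic in $(\tau,z)$. It can be written as
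\[
N(x)z+\sum_i\tau_ia_i+\sum_{k,l}z_kz_lb_{kl},\qquad N:=q\,(A+B),
\]
where $a_i$, $b_{kl}$ are germs of the same kind. By \eqref{positive}, $J:=\det N$ is positive off $Y_j(0)$. Substitute $\tau=J^2\theta$, $z=J\eta$, multiply by $\adj N$, and divide by $J^2$. The equation becomes
\[
\eta+(\adj N)\Bigl(\sum_i\theta_ia_i+\sum_{k,l}\eta_k\eta_lb_{kl}\Bigr)=0 .
\]
It has a solution $\eta(\theta,x)$, real analytic at $0$ and holomorphic in $\theta$, with $\eta(0,x)=0$. For $x\notin Y_j(0)$, local uniqueness and the identity theorem in $\theta$ give
\[
\widetilde\Psi\bigl(Q(x)J(x)^2\theta,x\bigr)=x+J(x)\eta(\theta,x).
\]
By continuity this holds for all $x$. So (H3) holds with $QJ^2$.
\end{proof}

The induction is complete. Let $\Psi$ now be the motion obtained for $j=n-1$. As a motion, it satisfies (I.2). Properties (I.1) and (I.3) follow from (H1), (H2) and definability, since a bi-Lipschitz analytic map between manifolds of equal dimension is a diffeomorphism.

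For (I.5), note that $t\mapsto f(\Phi(t,x))$ either vanishes identically or has no zero. Lemma \ref{Harnack}(i) bounds it by $C|f(0,x)|$, and the Schwarz Lemma gives the inequality.

The first half of (I.4) follows from (H3) and the next lemma, applied on $\R^{2n}$. The last step of its proof is Bernstein's classical argument for separately analytic functions.

\begin{lem}\label{blow}
Let $g(t,x)$ be a continuous germ at $0\in\C^m\times\R^k$, holomorphic in $t$. Suppose that $g(Q(x)\tau,x)$ is real analytic at $0$, for some real analytic germ $Q\not\equiv0$. Then $g$ is uniformly blow-analytic.
\end{lem}

\begin{proof}
Write $g=\sum g_\beta(x)t^\beta$, with $|g_\beta|\le Cr^{-|\beta|}$. By hypothesis, the functions $Q^{|\beta|}g_\beta$ extend holomorphically to one complex neighbourhood of $0$, with bounds $C^{|\beta|+1}$.

By Hironaka's theorem \cite{Hi}, there is a finite composite $\sigma$ of blowings-up with smooth centres such that $Q\circ\sigma$ is locally a unit times a monomial $z^\iota$. Work in a small polydisc about a real point of such a chart. Since $g_\beta$ is bounded on real points, $(Q^{|\beta|}g_\beta)\circ\sigma$ is divisible by $z^{|\beta|\iota}$. So $g_\beta\circ\sigma$ extends holomorphically to the polydisc. Estimating on the distinguished boundary, we find that it is bounded there by $C_1^{|\beta|+1}$.

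On real points we still have the bound $Cr^{-|\beta|}$. Given $\omega<1$, the two constants theorem, applied in each variable, gives
\[
|g_\beta\circ\sigma|\le\bigl(Cr^{-|\beta|}\bigr)^{\omega}\bigl(C_1^{|\beta|+1}\bigr)^{1-\omega}
\]
on a smaller polydisc, independent of $\beta$. If $\omega$ is close to $1$, then $\sum(g_\beta\circ\sigma)t^\beta$ converges normally there for $|t|\le r/2$. This radius does not depend on the chart.
\end{proof}

For the inverse we use the following observation.
\begin{itemize}
\item[(A)] A subanalytic germ $(\R,0)\to\K^n$ which, for every $k$, is within $O(|s|^k)$ of an arc, is itself an arc.
\end{itemize}
Indeed, its convergent Puiseux expansions for $s>0$ and for $s<0$ must then be one and the same power series.

The arc-analyticity of $\Phi^{-1}$ is a case of the inverse mapping theorem of \cite{FKP}; here is a direct proof. Let $(t(s),y(s))$ be an arc, with preimage $(t(s),x(s))$. Suppose that a polynomial $p$ satisfies $\Psi(t(s),p(s))-y(s)=O(s^k)$. For $k=1$ we can take $p=x(0)$. For $\xi\in\C^n$, the arc $\Psi(t(s),p(s)+\xi s^k)-y(s)$ is $O(s^k)$. Let $\chi(\xi)$ be its coefficient of $s^k$. By (I.2), $\chi-\id$ is a contraction, so $\chi$ has a zero. This raises $k$ by one. Since $|x(s)-p(s)|\le2|\Psi(t(s),p(s))-y(s)|$, (A) applies to $x(s)$.

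Finally, suppose that the skeleta are invariant under conjugation. At each step conjugation permutes the functions $h$. So, inductively, $R(\bar x)=R(x)$ and $E(\bar t,\bar x,\bar y)=\overline{E(t,x,y)}$. By uniqueness and continuity, $\widetilde\Psi$ commutes with conjugation. The final $Q$ does not vanish identically on $\R^n$, because $Y_{n-1}(0)$ is a proper complex analytic subset. So Lemma \ref{blow} also applies on $\R^n$. This proves (I.6), and Theorem I. \qed

\section{Proof of Theorems II and III.}\label{finite}

We use Mostowski's existence theorem \cite{Mo}: every complex analytic set germ has a Lipschitz stratification, and the skeleta can be taken algebraic if the set is. (For the algebraic case see also \cite{CH}.) We need the following symmetric form of it.

\begin{lem}\label{exist}
Given finitely many analytic germs in $(\C^N,0)$, a neighbourhood of $0$ has a Lipschitz stratification in which each of them is a union of strata. If they are algebraic, or invariant under conjugation, or both, then the skeleta can be taken so too.
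\end{lem}

\begin{proof}
We use irreducible germs or, in the algebraic case, irreducible algebraic sets. To \emph{close} a finite family of these is to add components of intersections, and in the invariant case conjugates, until nothing new appears. Begin with $\C^N$ and the components of the given sets, and close this family. Let $X^k$ be the union of the members of dimension at most $k$.

For $k=N-1,\dots,1$ in turn, if $\dim X^k=k$, choose a Lipschitz stratification $\mathcal W_k$ of $X^k$. Add the components of its skeleta of dimension less than $k$, and close the family again. This does not change $X^l$ for $l\ge k$. At the end, the $X^k$ form a stratification of a small neighbourhood of $0$.

Each member $G$ is a union of strata. Indeed, let $p\in G\cap(X^i\setminus X^{i-1})$. Near $p$, $X^i$ coincides with an $i$-dimensional member $G'$. A component of $G\cap G'$ through $p$ is a member not contained in $X^{i-1}$, so it is $G'$. Thus $G$ meets each stratum in an open and closed set.

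It follows that each stratum in $X^k$ lies in a stratum of $\mathcal W_k$. Let $X^{k-1}\subset W\subset X^k$. A stratified field on $W$ is then stratified for $\mathcal W_k$, and $W$ contains the $(k-1)$-skeleton of $\mathcal W_k$. Extend the field by property (E) of $\mathcal W_k$. The extension is unchanged on $X^{k-1}$ and tangent to $X^k\setminus X^{k-1}$, as required. For $k=N$, (E) is the usual extension of Lipschitz maps. For $k=0$, or $X^k=X^{k-1}$, it is trivial.
\end{proof}

\begin{proof}[Proof of Theorem II]
Apply Lemma \ref{exist} to the complex zero sets of the $f_i$. At a given point, straighten the stratum and apply Theorem I. In the algebraic case the coordinates can be chosen semialgebraic. If $\K=\R$, take the invariant stratification, use real coordinates at real points, and restrict by (I.6).
\end{proof}

\begin{proof}[Proof of the Addendum]
We prove the covering statement for the $\K$-points of any complex analytic germ $W\subset\C^m$, by induction on $k=\dim W$. Here $W$ is taken invariant if $\K=\R$, and algebraic if $f$ is polynomial.

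Apply Lemma \ref{exist} to $W\times\C^n$, $W\times0$ and the zero sets of the $f^i$. The induction hypothesis covers $W':=\{t\in W\mid(t,0)\in X^{k-1}\}$. In a small ball, the $\K$-points of $W\setminus W'$ have finitely many components $T$. For $t_0\in T$, the set $W\times0$ coincides near $(t_0,0)$ with a stratum. Choose coordinates $(t',t'')$ at $t_0$ with $W=\{t''=0\}$, and apply Theorem I with transverse variables $(t'',x)$. The trivialization preserves $\{t''=0\}$. Its restriction to this set is the required $\Psi$.

For contact equivalence, put $\Delta_t:=f_t\circ\Psi_t-f_{t_0}$ and, for $z\in\K^p$,
\[
\Theta_t(x,z):=\Bigl(\Psi_t(x),\ z+\frac{|z|^2}{|z|^2+|z-f_{t_0}(x)|^2}\,\Delta_t(x)\Bigr).
\]
The last term is $0$ where the denominator vanishes. This map preserves $\{z=0\}$ and sends the graph of $f_{t_0}$ to that of $f_t$. We have $|\Delta_t|\le C|t-t_0||f_{t_0}|$, and $\Lip\Delta_t\le C|t-t_0|$ by the Schwarz Lemma. The fraction has gradient at most $C/(|z|+|f_{t_0}|)$. So $\Lip(\Theta_t-\id)\le C|t-t_0|$. On an arc, either the fraction is meromorphic and bounded, or $\Delta_t$ vanishes identically. Thus $\Theta_t$ is arc-analytic. Its inverse is arc-analytic by the argument at the end of \S\ref{proof}.
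\end{proof}

\begin{proof}[Proof of Theorem III]
Consider first the analogue of $\sim$ for germs at $0$. Multiplying by positive constants, we may assume that the coefficients lie in a compact ball. Apply the Addendum to the universal family at each point of this ball. By compactness, tuples of bounded degree have finitely many classes of germs, in any number of variables.

We pass to $\R^n$ by stereographic projection (compare \cite{GO}). To $(f_i)$ attach the following homogeneous polynomials in $(z,z_1,z_2)\in\R^n\times\R\times\R$:
\[
(z_2-z_1)^df_i\Bigl(\frac z{z_2-z_1}\Bigr),\qquad z_2,\qquad z_2-z_1,\qquad|z|^2+z_1^2-z_2^2 .
\]
Suppose that the tuples attached to $(f_i)$ and $(g_i)$ have equivalent germs, by a map $H$. It suffices to show that $(f_i)\sim(g_i)$.

Since $H$ is semialgebraic and Lipschitz, the tangent map $D(\xi):=\lim_{w\to0^+}H(w\xi)/w$ exists, and the convergence is uniform on bounded sets. The map $D$ is semialgebraic, positively homogeneous and bi-Lipschitz. Its inverse is the tangent map of $H^{-1}$. By homogeneity, $D$ matches the two attached tuples up to positive factors which are bounded above and below.

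On a fixed ball, $\sup|H(w\xi)/w-D(\xi)|$ is a semialgebraic function of $w$ tending to $0$. So it is $O(w^\theta)$ for some $\theta>0$. For an arc $\gamma$, the germ $H(s^{2k}\gamma(s))/s^{2k}$ is an arc, and it is within $O(|s|^{2k\theta})$ of $D(\gamma(s))$. By (A), $D$ is arc-analytic. The same holds for $D^{-1}$.

Let $\Sigma$ be the sphere $\{z_2=1,\ |z|^2+z_1^2=1\}$. The map $\xi\mapsto D(\xi)/z_2(D(\xi))$ is a semialgebraic bi-Lipschitz homeomorphism of $\Sigma$, arc-analytic in both directions. It changes $1-z_1$ by a factor bounded above and below. Transport it to $\R^n$ by $x=z/(1-z_1)$. The identity
\[
|x-\tilde x|^2=\frac{|\xi-\tilde\xi|^2}{(1-z_1)(1-\tilde z_1)}
\]
shows that the resulting homeomorphism $h$ is bi-Lipschitz. It is semialgebraic, $h$ and $h^{-1}$ are arc-analytic, and $g_i\circ h=u_if_i$ with $C^{-1}\le u_i\le C$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{CH} P. Cubides Kovacsics and I. Halupczok, \emph{Arc-wise analytic t-stratifications}, arXiv:2106.11289.

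\bibitem{FKP} T. Fukui, K. Kurdyka and L. Paunescu, \emph{An inverse mapping theorem for arc-analytic homeomorphisms}, Banach Center Publ. \textbf{65} (2004).

\bibitem{GO} V. Grandjean and R. Oliveira, \emph{Stereographic compactification and affine bi-Lipschitz homeomorphisms}, Glasgow Math. J. (2024).

\bibitem{HS} R. Hardt and D. Sullivan, \emph{Variation of the Green function on Riemann surfaces and Whitney's holomorphic stratification conjecture}, Publ. Math. IH\'ES \textbf{68} (1988).

\bibitem{HP} J.-P. Henry and A. Parusi\'nski, \emph{Existence of moduli for bi-Lipschitz equivalence of analytic functions}, Compositio Math. \textbf{136} (2003); \emph{Invariants of bi-Lipschitz equivalence of real analytic functions}, Banach Center Publ. \textbf{65} (2004).

\bibitem{Hi} H. Hironaka, \emph{Resolution of singularities of an algebraic variety over a field of characteristic zero}, Ann. of Math. \textbf{79} (1964).

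\bibitem{Ko} S. Koike, \emph{On strong $C^0$-equivalence of real analytic functions}, J. Math. Soc. Japan \textbf{45} (1993).

\bibitem{Kuo} T.-C. Kuo, \emph{On classification of real singularities}, Invent. Math. \textbf{82} (1985).

\bibitem{KP} T.-C. Kuo and L. Paunescu, \emph{Equisingularity in $\R^2$ as Morse stability in infinitesimal calculus}, Proc. Japan Acad. Ser. A \textbf{81} (2005).

\bibitem{Mo} T. Mostowski, \emph{Lipschitz equisingularity}, Dissertationes Math. \textbf{243} (1985).

\bibitem{Pa} A. Parusi\'nski, \emph{Lipschitz properties of semi-analytic sets}, Ann. Inst. Fourier \textbf{38} (1988).

\bibitem{PP} A. Parusi\'nski and L. Paunescu, \emph{Arc-wise analytic stratification, Whitney fibering conjecture and Zariski equisingularity}, Adv. Math. \textbf{309} (2017); arXiv:1503.00130.

\bibitem{RY} N. Roytwarf and Y. Yomdin, \emph{Bernstein classes}, Ann. Inst. Fourier \textbf{47} (1997).

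\bibitem{RV} M. A. S. Ruas and G. Valette, \emph{$C^0$ and bi-Lipschitz $\mathcal K$-equivalence of mappings}, Math. Z. \textbf{269} (2011).

\bibitem{V1} G. Valette, \emph{Lipschitz triangulations}, Illinois J. Math. \textbf{49} (2005).

\bibitem{V2} G. Valette, \emph{Regular vectors and bi-Lipschitz trivial stratifications in o-minimal structures}, arXiv:2110.05759.

\bibitem{Wh} H. Whitney, \emph{Local properties of analytic varieties}, in Differential and Combinatorial Topology, Princeton Univ. Press, 1965.

\bibitem{YC} Y. Yomdin and G. Comte, \emph{Tame Geometry with Application in Smooth Analysis}, Lecture Notes in Math. \textbf{1834}, Springer, 2004.

\end{thebibliography}
\end{document}
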